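\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,parskip}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem*{Remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\h}{\mathbb H}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\lm}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\as}[1]{\langle #1\rangle}
\newcommand{\HS}{\mathrm{HS}}
\let\Im\undefined
\let\Re\undefined
\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{The transition from GOE to Poisson statistics for L\'evy matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

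\begin{abstract}
We study symmetric $N\times N$ matrices with independent $\al$-stable entries, $0<\al<1$. Their local limit is an operator on a random tree. We prove that the local eigenvalue statistics are those of the GOE where this operator has absolutely continuous spectrum, and are Poisson elsewhere. The convergence holds in measure with respect to the energy. The eigenvectors are spread over order $N$ sites in the first case and concentrate on boundedly many sites in the second.
\end{abstract}
\maketitle

\section{Introduction and main results}

L\'evy matrices are symmetric random matrices whose independent entries have tails of index $\al<2$. Cizeau and Bouchaud \cite{CB} introduced them and found evidence for an Anderson transition. For $\al<1$, Tarquini, Biroli and Tarzia \cite{TBT} predicted two phases, separated by a mobility edge. One has extended eigenvectors and the eigenvalue statistics of the Gaussian orthogonal ensemble (GOE). The other has localized eigenvectors and Poisson statistics.

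The limiting eigenvalue distribution was found in \cite{BAG,BDG} and the local limit in \cite{BCC}. The first results on eigenvectors are due to Bordenave and Guionnet \cite{BG1,BG2}. Aggarwal, Lopatto and Yau \cite{ALY} proved GOE statistics at all non-zero energies for $1<\al<2$. For $\al<1$ their result covers a small neighborhood of zero and omits countably many $\al$. Aggarwal, Bordenave and Lopatto \cite{ABL} established a mobility edge for the local limit. Their conclusions for the matrices concern spectral windows that shrink only after $N\to\infty$, and so do not determine the local statistics. Poisson statistics are known for the extreme eigenvalues \cite{ABP,So}, which are of order $N^{1/\al}$. To our knowledge they were not known at any bounded energy.

Here we prove both halves of the prediction on local statistics, in the whole of each phase and for every $\al\in(0,1)$.

Our starting point is the method of Keller, Lenz and Warzel \cite{KLW} for trees of finite cone type, which builds on \cite{FHS}. They compare two solutions of the Green function recursion. The discrepancy at the root is expanded into a convex combination of the discrepancies further out, with weights given by the imaginary parts of one solution. Contraction comes in part from the strictness of Jensen's inequality, and the resulting vector inequality is closed with a Perron--Frobenius vector. In \cite{KLW} the two solutions are close because the disorder is small. We take one solution from the infinite tree and one from the finite matrix, and we replace smallness by harmonicity, as in \cite{ASW}.

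Recently, bulk universality was proved for very sparse Erd\H os--R\'enyi graphs \cite{HK} and for random regular graphs \cite{BH,HHW,O1}, also with weak disorder \cite{O2}. The proofs below do not use these works.

\subsection{The model}
Fix $\al\in(0,1)$. Let $Y$ be symmetric and $\al$-stable with $\PP(|Y|>t)\sim t^{-\al}$. The \emph{L\'evy matrix} $H=(h_{xy})_{x,y\le N}$ is symmetric, and the $h_{xy}$, $x\le y$, are independent copies of $N^{-1/\al}Y$. We write $E_j$ and $u_j$ for its eigenvalues and orthonormal eigenvectors, and set
$$\Xi_{N,E}=\sum_j\de_{x_j},\qquad x_j=N(E_j-E).$$

The local limit of $H$ lives on the Poisson weighted infinite tree. At each vertex, the squared weights $(\xi_j)$ of the forward edges form an independent Poisson process on $(0,\infty)$ with intensity $\nu(d\xi)=\frac\al2\xi^{-1-\al/2}d\xi$. The weighted adjacency operator is almost surely essentially self adjoint \cite{BCC}. Its Green function $R(z)$ at the root is a Herglotz function on the upper half plane $\h$, and
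\begin{equation}\label{e:rec}\tag{$\clubsuit$}
X(z):=-\frac1{R(z)}=z+\sum_j\xi_jR_j(z),
\end{equation}
where the $R_j$ are independent copies of $R$. The empirical eigenvalue distribution of $H$ converges to the measure with Borel transform $m=\EE R$. We denote its density by $\rho$.

Call $E\ne0$ \emph{regular} if $R(E)=R(E+i0)$ exists and is finite and non-zero almost surely. Almost every $E$ is regular. Let
$$\Sigma=\{E\text{ regular}\mid \PP(\Im R(E)>0)>0\}.$$
This is an essential support of the absolutely continuous spectrum at the root of the tree.

\subsection{Main results}
We say that random functions of $E$ converge \emph{in measure on} $J\subset\R$ if they converge in $(dE\otimes\PP)$-measure over every compact subset of $J$. Let $\dist$ metrize convergence in law of point processes. Let $\mathrm{Sine}_1(\rho)$ be the bulk limit of the GOE and $\mathrm{Poi}(\rho)$ the Poisson process, both with intensity $\rho$.

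\begin{thm}\label{t:stat}
For every $\al\in(0,1)$, as $N\to\infty$,
\begin{align*}
\dist\big(\Xi_{N,E},\mathrm{Sine}_1(\rho(E))\big)&\to0\quad\text{in measure on }\Sigma,\\
\dist\big(\Xi_{N,E},\mathrm{Poi}(\rho(E))\big)&\to0\quad\text{in measure on }\R\setminus\Sigma.
\end{align*}
\end{thm}

\begin{thm}\label{t:vec}
Let $L>0$ and let $T_N\to\infty$ arbitrarily slowly. Then
\begin{align*}
\sum_{j:|x_j|\le L}\sum_y u_j(y)^2\,\one\{u_j(y)^2>T_N/N\}&\to0\quad\text{in measure on }\Sigma,\\
\sum_{j:|x_j|\le L}\sum_y u_j(y)^2\,\one\{u_j(y)^2<1/T_N\}&\to0\quad\text{in measure on }\R\setminus\Sigma.
\end{align*}
\end{thm}

\begin{Remark}
(a) Both phases occur. By \cite{ABL,BG2}, up to null sets, $\Sigma$ is bounded and contains a neighborhood of zero. For $\al$ near $0$ or $1$ it is a single interval $(-E_{\rm mob},E_{\rm mob})$, see \cite{ABL}. In that case the statistics change from GOE to Poisson exactly at $\pm E_{\rm mob}$. We do not use these facts, and we do not show that $\Sigma$ is an interval for the remaining $\al$.

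(b) Theorem~\ref{t:vec} rules out a set of energies of positive measure on which eigenvectors occupy an unbounded but vanishing fraction of the sites.

(c) The theorems allow an exceptional set of energies that depends on $N$ and whose measure in any bounded interval tends to zero. In its range, \cite{ALY} gives more, namely every fixed energy and bounds on $\|u_j\|_\infty$.
\end{Remark}

In Section~\ref{s:green} we state a stability theorem for the Green function and explain the strategy. Sections~\ref{s:contr}, \ref{s:VI} and~\ref{s:inv} contain the three main steps, which are combined in Section~\ref{s:proofs}.

\section{The Green function near the real axis}\label{s:green}

\subsection{Basic facts}
Let $G(z)=(H-z)^{-1}$ and $\eta=\Im z$. Given an index $o$, a prime refers to the minor without $o$, and $h=(h_y)=(h_{oy})_{y\ne o}$. We use the Ward identity $\sum_y|G_{xy}|^2=\Im G_{xx}/\eta$ and the Schur formulas
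$$-\frac1{G_{oo}}=z-h_{oo}+\as{h,G'h},\quad G_{oy}=-G_{oo}\sum_vh_vG'_{vy},\quad G'_{xy}=G_{xy}-\frac{G_{xo}G_{oy}}{G_{oo}}.$$
They imply
\begin{equation}\label{e:rem}
\sum_{x\ne o}|G_{xx}-G'_{xx}|\le1/\eta .
\end{equation}

We need two standard properties of stable laws.
\begin{itemize}
\item[(S1)] If $p_N$ is the density of an entry, then $N|t|^{1+\al}p_N(t)$ is bounded and tends to $\al/2$ as $N^{1/\al}|t|\to\infty$.
\item[(S2)] One has $h_y=\sqrt{A_y}\,\gamma_y$, with $\gamma_y$ standard Gaussian and $A_y>0$ independent of it, where $\EE e^{-tA_y}=\exp(-ct^{\al/2}/N)$.
\end{itemize}
By (S1), $\EE\min(1,th_y^2)\le Ct^{\al/2}/N$ and $\EE(h_y^2;|h_y|\le t)\le Ct^{2-\al}/N$.

\begin{lemma}\label{l:row}
Let $H'$ be a deterministic symmetric matrix of size $n\le N$.

(a) For $1/N\le\eta\le1$, the expected chordal distance between $z-h_{oo}+\as{h,G'h}$ and $z+\sum_yh_y^2G'_{yy}$ is at most $C(N\eta)^{-\al/4}$.

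(b) Suppose that $n/N\to1$ and that the empirical laws of vectors $g_1,\dots,g_n\in\C^2$ converge weakly to $\Pi$, with bounded moments of order $1/2$. Then $\sum_yh_y^2g_y$ converges in law to $\sum_j\xi_jg_j$, with independent $g_j$ of law $\Pi$.

Both statements remain true if one $h_v$ is replaced by zero.
\end{lemma}
\begin{proof}
(a) The entry $h_{oo}$ contributes $O(1/N)$. Let $Q=\sum_{x\ne y}h_xh_yG'_{xy}$ and $D=1+\sum_xh_x^2\Im G'_{xx}$. The squared chordal error caused by $Q$ is at most $C|Q|^2/D$. Let $D_y$ be $D$ without the term $y$. Averaging over the signs gives
$$\EE\Big(\frac{|Q|^2}D;\max|h_y|\le t\Big)\le\frac{Ct^{2-\al}}N\,\EE\sum_y\frac{\sum_{x\ne y}h_x^2|G'_{xy}|^2}{D_y}.$$
All but at most one $y$ satisfy $D_y\ge D/2$. By the Ward identity they contribute at most $2/\eta$ together, and the remaining one at most $1/\eta$. Since $\PP(\max|h_y|>t)\le Ct^{-\al}$, the choice $t=(N\eta)^{1/2}$ proves (a).

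(b) The terms with $|h_y|>\de$ converge by Poisson approximation. The sum of the others has a moment of order $1/2$ that is $O(\de^{1-\al})$.
\end{proof}

For regular $E$, let $\mu_E$ be the law of $R(E)$. The next lemma rests on the fixed point equation of \cite{BAG,BDG}.

\begin{lemma}\label{l:tree}
For $\be>0$, the function $y_\be(z)=\EE(-iR(z))^\be$ extends analytically across $\R\setminus\{0\}$, and $y_\be(E)\to0$ as $|E|\to\infty$. For regular $E$, the law $\mu_E$ solves \eqref{e:rec}. If $E\in\Sigma$, then $\pi\rho(E)=\EE\Im R(E)$. Otherwise $X(E)$ is real and has a bounded continuous density, whose value at $0$ is $\rho(E)$.
\end{lemma}
\begin{proof}
Put $y=y_{\al/2}$ and $c=\Gamma(1-\al/2)$. By \eqref{e:rec}, $\EE e^{iuX(z)}=\exp(iuz-cu^{\al/2}y)$ for $u>0$. Hence
\begin{equation}\label{e:y}
y_\be=\frac1{\Gamma(\be)}\int_0^\infty u^{\be-1}e^{iuz-cu^{\al/2}y}\,du=(-iz)^{-\be}\phi_\be\big((-iz)^{-\al/2}y\big),
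\end{equation}
where $\phi_\be(\zeta)=\Gamma(\be)^{-1}\int_0^\infty u^{\be-1}e^{-u-cu^{\al/2}\zeta}du$ is entire.

Take $\be=\al/2$. As $|\arg y|\le\pi\al/4$, the integral gives $|y|\le C/|y|$, so $y$ is bounded. The $y$-derivative of the left side minus the right side of \eqref{e:y} is $1+c'y_\al$ with $c'>0$. Its real part is at least one because $\al<1$. Thus the implicit function theorem applies at any limit point of $y(z)$ as $z\to E\ne0$, and it gives the extension. Formula \eqref{e:y} then gives the extension and the decay of all $y_\be$. It also shows $y(E)\neq0$, so $\Re y(E)>0$.

For $\be<1$ we have $|R|^\be\le\Re(-iR)^\be/\cos(\pi\be/2)$. So these moments stay bounded as $\eta\to0$, and \eqref{e:rec} passes to the limit.

If $E\in\Sigma$, then $\Im X(E+i\eta)$ dominates a positive $\al/2$-stable variable whose scale is bounded below. Hence $\EE|R(E+i\eta)|^2$ is bounded and $\Im m(E)=\EE\Im R(E)$. If $E\notin\Sigma$, then \eqref{e:y} with $\be=1$ reads $\pi\rho(E)=\Re\int_0^\infty\EE e^{iuX(E)}du$, and Fourier inversion applies.
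\end{proof}

\subsection{A stability theorem}
Let $\mu_N(z)=N^{-1}\sum_x\de_{G_{xx}(z)}$, and let $d$ be the transport distance with cost $|g-g'|^{1/2}$. For fixed $z\in\h$, $G_{11}(z)$ converges in law to $R(z)$, see \cite{BCC}. By \eqref{e:rem} and Azuma's inequality, $\mu_N(z)$ converges in probability to the law of $R(z)$. This holds locally uniformly in $z$, by equicontinuity. We extend it to all scales above the eigenvalue spacing.

\begin{thm}\label{t:local}
If $\eta_N\to0$ and $N\eta_N\to\infty$, then $d(\mu_N(E+i\eta_N),\mu_E)\to0$ in measure on $\R$.
\end{thm}

\subsection{Strategy of the proof}
To prove Theorem~\ref{t:local} we move $z$ towards the real axis along a Brownian path, and we stop if the diagonal of $G$ has changed by a small fixed amount. In the limit, the initial and final diagonals give two coupled solutions $g,g'$ of \eqref{e:rec}. The \emph{contraction estimate} says that a weighted mean of $\log|g'/g|$ is negative unless $|g'|=|g|$. Harmonicity forces this mean to be zero. Hence the path reaches the height $\eta_N$ without being stopped.

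Outside $\Sigma$, the recursion for fractional moments of $G_{xy}$ is governed by a positive $2\times2$ matrix. Its Perron--Frobenius eigenvalue is below one at almost every such energy. The resulting \emph{vector inequality} shows that eigenvectors near $E$ couple to a new row with strength $o(1/N)$. A new row can therefore insert an eigenvalue without moving the others. This gives Mecke's equation, which characterizes the Poisson process \cite{LP}.

Inside $\Sigma$, conditioning finitely many rows on a suitable rare event hardly changes the law of the spectrum, because many other rows have the same pattern. By Theorem~\ref{t:local}, these rows act as a Gaussian perturbation of finite rank. So every limit of $\Xi_{N,E}$ has an \emph{invariance property}, and we show that only $\mathrm{Sine}_1$ has it.

\section{The contraction estimate}\label{s:contr}

\subsection{An invariant weight}
For a law $\Pi$ of pairs $(g,g')$ in $\overline\h\setminus\{0\}$ with finite moments of order $1/2$, let $\mathcal T\Pi$ be the law of
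$$g_o=-\Big(E+\sum_j\xi_jg_j\Big)^{-1},\qquad g_o'=-\Big(E+\sum_j\xi_jg_j'\Big)^{-1},$$
where the $(g_j,g_j')$ are independent with law $\Pi$. For $E\in\Sigma$ the law $\mu_E$ is carried by $\h$, since the sum in \eqref{e:rec} is infinite. Define
$$w(g)=\iint\frac{\xi\,\Im g\,\Im\tilde g}{|1-\xi g\tilde g|^2}\,\nu(d\xi)\,\mu_E(d\tilde g).$$
The integrand is at most $\min(1/4,4\xi|g\tilde g|)$, so $0<w(g)\le C|g|^{\al/2}$ on $\h$. This weight plays the role of the Perron--Frobenius vector of \cite{KLW}. Stationary measures of this kind also appear in \cite{AS}.

\begin{prop}[Contraction estimate]\label{p:contr}
Let $E\in\Sigma$. Suppose that $\mathcal T\Pi=\Pi$, that the first marginal of $\Pi$ is $\mu_E$, and that $\Pi(\Im g'>0)>0$. If $w(g)\log|g'/g|$ is integrable, then
$$\int w(g)\log|g'/g|\,d\Pi\le0,$$
and equality implies $|g'|=|g|$ almost surely.
\end{prop}
\begin{proof}
As before, $\Im g'>0$ almost surely. Put $r=\Im g'/\Im g$ and $p_j=\xi_j\Im g_j/\sum_i\xi_i\Im g_i$. Taking imaginary parts gives the expansion
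\begin{equation}\label{e:exp}
r_o=|g_o'/g_o|^2\sum_jp_jr_j,\qquad\sum_jp_j=1 .
\end{equation}
We claim that for all $F\ge0$
\begin{equation}\label{e:stat}
\EE\Big(w(g_o)\sum_jp_jF(g_j,g_j')\Big)=\int w(g)F(g,g')\,d\Pi .
\end{equation}
Indeed, $\Im g_o/|1-\xi g_o\tilde g|^2=\sum_j\xi_j\Im g_j/|E+\sum_j\xi_jg_j+\xi\tilde g|^2$. By Mecke's formula \cite{LP}, the left side of \eqref{e:stat} is
$$\iint\EE\,\frac{F(g,g')\,\xi'\Im g\;\xi\Im\tilde g}{|X(E)+\xi'g+\xi\tilde g|^2}\,\nu(d\xi)\nu(d\xi'),$$
with $(g,g')$, $\tilde g$ and $X(E)$ independent. Expanding $\tilde g$ in the definition of $w$ by \eqref{e:rec} gives the same expression for the right side.

Let $\mathbb Q$ be the probability measure on configurations with a marked index $j$ whose weight is proportional to $w(g_o)p_j$. By \eqref{e:stat}, $r_o$ and $r_j$ have the same law under $\mathbb Q$. The variable $V=r_j/\sum_ip_ir_i$ has mean one, and
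$$\log r_o-\log r_j=2\log|g_o'/g_o|-\log V .$$
The negative part of this difference is integrable. Truncate $\log r_o$ and $\log r_j$ at $\pm K$. The truncated difference has mean zero, and its positive and negative parts increase with $K$. So the difference itself has mean zero, and by Jensen's inequality
$$2\,\EE_{\mathbb Q}\log|g_o'/g_o|=\EE_{\mathbb Q}\log V\le0 .$$
In case of equality, $V=1$ and all $r_j$ agree. Being independent, they equal one constant. Then \eqref{e:exp} gives $|g_o'|=|g_o|$.
\end{proof}

\subsection{An approximate recursion}
Fix $z_0\in\h$ and a Lipschitz function $F$ on the square of the Riemann sphere. Write $\mathbf z=(z_0,z)$ and $\mathbf g_x=(G_{xx}(z_0),G_{xx}(z))$. With an independent row $\tilde h$ and componentwise inverses, put
$$\Delta(z)=\EE_{\tilde h}F\Big(-\Big(\mathbf z+\sum_y\tilde h_y^2\mathbf g_y\Big)^{-1}\Big)-\frac1N\sum_xF(\mathbf g_x).$$

\begin{lemma}\label{l:defect}
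We have $|\nabla\Delta(z)|\le C/\Im z$. If $\Im z,\Im z_0\in[\eta,1]$ and $N\eta\ge1$, then $\EE\Delta(z)^2\le C(N\eta)^{-\al/4}$.
\end{lemma}
\begin{proof}
By the Schwarz--Pick lemma, the chordal derivative of a Herglotz function is at most $1/\Im z$. This gives the first claim.

Let $T$ be the first term of $\Delta$. By exchangeability, $\EE\Delta^2=\EE\,\Delta\,(T-F(\mathbf g_o))$. By \eqref{e:rem}, (S1) and concavity, passing to the minor without $o$ changes $T$ and $\Delta$ by $O((N\eta)^{-\al/2})$. Given the minor, the mean of $T'-F(\mathbf g_o)$ is $O((N\eta)^{-\al/4})$ by Lemma~\ref{l:row}(a).
\end{proof}

\subsection{Proof of the stability theorem}
\begin{proof}[Proof of Theorem~\ref{t:local}]
Let $z_0=E+i\eta_0$. Choose $\eta_0\to0$ with $\eta_0\ge\max(2\eta_N,N^{-1/2})$, independently of $E$ in a bounded interval. If this convergence is slow enough, then for regular $E$ we have $d(\mu_N(z_0),\mu_E)\to0$ in probability, and $\EE|G_{11}(z_0)|^{2/3}$ is bounded.

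Fix a regular $E$ and $\eps>0$. If $E\in\Sigma$, we require $\eps<\EE(\Im R(E))^{1/2}$. Let $Z_t$ be a planar Brownian motion from $z_0$, independent of $H$. Let $\tau$ be the first time at which $\Im Z_t=\eta_N$ or
$$D(Z_t):=\frac1N\sum_x|G_{xx}(Z_t)-G_{xx}(z_0)|^{1/2}=\eps .$$
Then $Z_\tau\to E$ in probability. Let $\Pi_N$ be the empirical law of the pairs $(g,g')=(G_{xx}(z_0),G_{xx}(Z_\tau))$.

\emph{Step 1: $\Delta(Z_\tau)\to0$ in probability.} If $|\Delta(Z_\tau)|>\de$, then $|\Delta|>\de/2$ on a disc of radius $c\Im Z_\tau$ about $Z_\tau$, where $c=c(\de)\le1/2$. The mean exit time from this disc is $(c\Im Z_\tau)^2/2$. Before it hits zero, $\Im Z$ spends an expected time of at most $2y\,dy$ in $dy$. Integrating $\Delta(Z_t)^2/(\Im Z_t)^2$ over time and using Lemma~\ref{l:defect}, we get
$$\PP\big(|\Delta(Z_\tau)|>\de,\ \Im Z_\tau\le\tfrac12\big)\le C_\de\int_{\eta_N/2}^1\big(N\min(y,\eta_0)\big)^{-\al/4}\frac{dy}y\to0 .$$

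\emph{Step 2: harmonicity.} For $g\in\h$ we have $|g|^{2/3}\le2\Re(-ig)^{2/3}$. Apply optional stopping to $G_{xx}$ and $-1/G_{xx}$. Under the mean measure $\EE\Pi_N$ this gives
\begin{equation}\label{e:mart}
\EE\big(|g'/g|^{\pm2/3}\mid g\big)\le2,\qquad\EE\big(\log|g'/g|\mid g\big)=0,\qquad\EE\big(\sqrt{g'}/\sqrt g\mid g\big)=1 .
\end{equation}
The first bound holds for all earlier stopping times as well, and it provides the uniform integrability for the two identities. It also gives tightness. Let $\Pi$ be a limit in law of $\Pi_N$ along a subsequence. Its first marginal is $\mu_E$, and \eqref{e:mart} holds for $\EE\Pi$. By Step~1 and Lemma~\ref{l:row}(b), $\mathcal T\Pi=\Pi$ almost surely.

\emph{Step 3: $g'=g$ under $\Pi$.} Let $E\in\Sigma$. Since $\int|g-g'|^{1/2}d\Pi\le\eps$, we have $\Pi(\Im g'>0)>0$. By \eqref{e:mart}, the integral in Proposition~\ref{p:contr} exists and has mean zero. Thus it vanishes almost surely, and $|g'|=|g|$. The last identity in \eqref{e:mart} now forces $g'=g$.

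For $E\notin\Sigma$ we use the bounded martingale $\mathsf c(G_{xx}(Z_t))$, where $\mathsf c(g)=(g-i)/(g+i)$. It gives $\EE|\mathsf c(g')-\mathsf c(g)|^2\le1-\EE|\mathsf c(g)|^2$, which vanishes in the limit.

\emph{Step 4.} By Step~3 and the moment bounds, $\EE D(Z_\tau)\to0$. So, with probability tending to one, $Z_\tau$ is the point $E'+i\eta_N$ at which $Z$ first reaches the height $\eta_N$. Hence $d(\mu_N(E'+i\eta_N),\mu_E)\to0$ in probability. Now let $E$ be uniform in a bounded interval. The variable $E'-E$ is Cauchy with width $\eta_0-\eta_N$ and is independent of $E$ and $H$. Therefore the density of $E'$ tends to that of $E$ in $L^1$, and $d(\mu_E,\mu_{E'})\to0$ in probability by Lusin's theorem.
\end{proof}

\section{A vector inequality}\label{s:VI}

In this section $E\notin\Sigma$ is regular and $X=X(E)$.

\subsection{The linearized recursion}
Put $p_\pm=\EE(|R(E)|^\al;\pm R(E)>0)$. Both numbers are positive: by \eqref{e:rec}, $X$ takes every sign that $R(E)$ takes, and $R(E)=-1/X$. For $\al<\Re s<2-\al$ let $a=(s-\al)/2$ and $b=(s+\al)/2$. For signs $\si,\tau$ define
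$$M_{\si\tau}(s)=\frac\al2\,\EE\int_0^\infty t^{a-1}|X+\si t|^{-b}\,\one\{\tau(X+\si t)<0\}\,dt .$$
In terms of the Beta function,
$$M_{\si\si}=\tfrac\al2\mathrm B(a,1-b)p_\si,\qquad M_{\si,-\si}=\tfrac\al2\big(\mathrm B(a,\al)p_{-\si}+\mathrm B(1-b,\al)p_\si\big).$$
For $\Re s=1$ we have $1-b=\bar a$, so $M(s)$ is Hermitian. Let $\lm(E)$ be the largest eigenvalue of $M(1)$. This reduction of the stability criterion of \cite{AAT} to two dimensions is due to \cite{TBT,ABL}. The bound $\lm\le1$ below corresponds to the delocalization criterion of \cite{ABL}. We include a short proof.

\begin{prop}\label{p:lm}
For almost every $E\notin\Sigma$ we have $\lm(E)<1$.
\end{prop}
\begin{proof}
Since $y_\al(E)=e^{-i\pi\al/2}p_++e^{i\pi\al/2}p_-$, the determinant of $1-M(1)$ is a fixed polynomial in $\Re y_\al(E)$ and $\Im y_\al(E)$. By Lemma~\ref{l:tree}, this expression is real analytic on $\R\setminus\{0\}$ and tends to one at $\pm\infty$. So $\lm(E)=1$ for at most countably many $E$. It remains to show $\lm(E)\le1$.

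For $z=E+i\eta$ consider the measure $\kappa_\eta=\EE(|R|^{\al/2};R/|R|\in\cdot)$ on the half circle. By \eqref{e:rec}, $X(z)=z+\sum_jt_je_j$ for a Poisson process $(t_j,e_j)$ of intensity $\nu\otimes\kappa_\eta$, and
\begin{equation}\label{e:kappa}
\textstyle\int\varphi\,d\kappa_\eta=\EE\big(|X(z)|^{-\al/2}\varphi(-|X(z)|/X(z))\big).
\end{equation}
The support of $X(z)$ contains $z$, and hence also $z-t\bar z$ for all $t>0$. So $\kappa_\eta$ charges every arc on which $\Im e>\eta/|z|$.

Let $\de\to0$ so slowly that $\Im X(z)/\de\to0$ in probability and $\kappa_\eta(\Im e\ge\de)\to0$. Fix $\ell>0$. On $W=\{0\le\log(\Im e/\de)\le\ell\}$ use the coordinates $\si=\operatorname{sign}\Re e$ and $u=\log(\Im e/\de)$. Normalize $\kappa_\eta|_W$ to mass one, and let $\kappa$ be a limit point as $\eta\to0$.

For $\varphi\ge0$, keep in \eqref{e:kappa} only the event that exactly one point $(t,e)$ lies in $[1/K,K]\times W$. In the limit, a point with coordinates $(\si,u)$ produces the coordinates $(-\operatorname{sign}(X+\si t),\,u+\log(t/|X+\si t|))$ and the weight $|X+\si t|^{-\al/2}$. By Fatou's lemma and $K\to\infty$, on $(0,\ell)$ we obtain
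$$\kappa_\tau(du)\ge\psi_\tau(u)\,du,\qquad\psi_\tau(u):=\sum_\si\int k_{\si\tau}(u-u')\,\kappa_\si(du').$$
Here the functions $k_{\si\tau}$ are positive almost everywhere, and $\int k_{\si\tau}(u)e^{su/2}du=M_{\si\tau}(s)$.

Thus $e^{u/2}\psi(u)$ is a positive supersolution on $(0,\ell)$ for the convolution kernel $e^{u/2}k(u)$. This kernel is symmetric, since its Fourier transform is Hermitian. By the Schur test its norm on $L^2((0,\ell);\R^2)$ is at most one. Testing with constant vectors and letting $\ell\to\infty$ gives $\lm(E)\le1$.
\end{proof}

From now on assume $\lm(E)<1$. Fix $s\in(\al,1)$ such that the Perron--Frobenius eigenvalue $\lm_s$ of $M(s)$ is below one. Write the right eigenvector as $(v_+,v_-)=(1,e^{\pi\vartheta})$, and set
$$F(g)=|g|^{-a}e^{\vartheta\arg g}=|g^{-a-i\vartheta}|.$$
Then for all $g\in\overline\h\setminus\{0\}$
\begin{equation}\label{e:PF}
\frac1{F(g)}\,\EE\int\frac{\xi^{s/2}}{|X+\xi g|^s}\,F\Big(\frac{-1}{X+\xi g}\Big)\nu(d\xi)\le\lm_s .
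\end{equation}
Indeed, the left side is a continuous function of $\arg g$ alone, and it equals $\lm_s$ for real $g$. It is an integral of moduli of analytic functions. So it is subharmonic, and hence convex in $\arg g$.

\subsection{A one step estimate}
For the rest of the section let
$$z=E+i\eta,\qquad\eta=(\log N)^6/N .$$
A sequence of deterministic matrices $H'$ of sizes $n\le N$, $n/N\to1$, is \emph{admissible} if the empirical law of the $G'_{yy}(z)$ converges to $\mu_E$ in the distance $d$. By \eqref{e:rem}, removing an index moves this law by at most $C_0(N\eta)^{-1/2}$, and so it preserves admissibility.

\begin{lemma}\label{l:dens}
Let $H'$ be admissible, and let $Q$ be real symmetric with $|Q_{xy}-G'_{xy}|^2\le C\Im G'_{xx}\Im G'_{yy}$. One index may be omitted.

(a) For large $N$, the characteristic function of $\as{h,Qh}$ is bounded by $C(1+|u|)^{-3/2}$.

(b) If $q\ge0$ are real matrices with $N^{-1}\sum_yq_{yy}^{\al/2}\to0$, then the law of $\as{h,Qh}$ restricted to the event $\as{h,qh}>1$ has a density that tends to zero uniformly.
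\end{lemma}
\begin{proof}
The law $\mu_E$ is carried by $\R\setminus\{0\}$. So there is a set $S$ of at least $cN$ indices on which $|Q_{yy}|\ge c$ and $\Im G'_{yy}=o(1)$. By the Ward identity, each $y\in S$ has only $o(N)$ partners $x\in S$ with $|Q_{xy}|>c/4$.

Use (S2) and split $S$ into three equal parts. From each part in turn, choose the index $y_i$ with the largest $A_y$ among those that are not partners of earlier choices. The corresponding $3\times3$ block of $Q$ is diagonally dominant. Hence the third largest singular value $\si_3$ of $\sqrt AQ\sqrt A$ is at least $(c/2)\min_iA_{y_i}$. A maximum of order $N$ copies of $A_y$ has bounded negative moments, so $\EE\si_3^{-2}\le C$. Given $A$, the characteristic function is bounded by $(1+4u^2\si_3^2)^{-3/4}$. This proves (a).

For (b), note that $\bar q=\sum_yA_yq_{yy}\to0$ in probability. Bound the indicator of the event by $\exp((\as{h,qh}-1)/4\bar q)$. Given $A$, the factor $\exp(\as{h,qh}/4\bar q)$ turns the law of $\gamma$ into a Gaussian measure of mass at most $\sqrt2$ and covariance at least one. This does not decrease $\si_3$. So the density is at most $C\EE(\si_3^{-1}e^{-1/4\bar q})\to0$.
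\end{proof}

\begin{lemma}\label{l:int}
For $0<a<1/2$, $a<\be<1$ and $u_1,u_2\in\C$,
$$\int_\R\frac{|u|^{2a-1}\,du}{|u-u_1|^\be|u-u_2|^\be}\le C\big(|u_1u_2|^{a-\be}+|u_1-u_2|^{2(a-\be)}\big).$$
\end{lemma}
\begin{proof}
By homogeneity let $|u_1|\le|u_2|=1$. If $|u_1|\le1/2$, the integral is at most $C+C\int|u|^{a-1}|u-u_1|^{-\be}du\le C|u_1|^{a-\be}$. Otherwise choose $\be'\in(\max(\be,1/2),1)$ with $2\be'-1\le2(\be-a)$. The integral is then at most $C+C\int|u-u_1|^{-\be'}|u-u_2|^{-\be'}du\le C|u_1-u_2|^{1-2\be'}$.
\end{proof}

\begin{lemma}[One step estimate]\label{l:step}
Border an admissible $H'$ by a random row with index $o$. Then $\EE|G_{oo}|^\be\le C_\be$ for $0<\be<1$. Moreover, uniformly in $v$,
$$N\EE\big(|h_vG_{oo}|^sF(G_{oo})\big)\le(\lm_s+o(1))F(G'_{vv}),\qquad N\EE|h_vG_{oo}|^s\le CF(G'_{vv}).$$
\end{lemma}
\begin{proof}
By Lemma~\ref{l:dens}(a) with $Q=\Re G'$, the real part of $1/G_{oo}$ has a bounded density. This gives the first claim.

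Put $u=h_v|G'_{vv}|^{1/2}$ and $e=G'_{vv}/|G'_{vv}|$. Then
$$-1/G_{oo}=X_1+2\zeta u+eu^2=e(u-u_1)(u-u_2),\qquad\zeta=|G'_{vv}|^{-1/2}\sum_{y\ne v}h_yG'_{vy},$$
where $X_1$ is the value at $h_v=0$. We have $|u_1u_2|=|X_1|$ and $|u_1-u_2|^2=4|X_2|$. Here $X_2=X_1-\zeta^2/e$ is the value of $-1/G_{oo}$ after deleting the index $v$. By Lemma~\ref{l:dens}(a), all negative moments of $X_1$ and $X_2$ of order less than one are bounded.

Now integrate over $h_v$ first. By (S1), $N|h_v|^sp_N(h_v)\,dh_v$ equals $\frac\al2|G'_{vv}|^{-a}|u|^{2a-1}du$ times a bounded factor. This factor tends to one for each $u\neq0$, because $|G'_{vv}|\le N$. Lemma~\ref{l:int} with $\be=s$ gives the last claim, as $s-a<1$.

For the middle claim, pass to a subsequence along which $e$ converges. By Lemma~\ref{l:row}, $X_1\to X$ in law. The real and imaginary parts of $\zeta$ are stable with scale $O((N\eta)^{-1/2})$, by the Ward identity. So the roots $u_1,u_2$ converge in law to distinct non-zero limits, and the integrals over $u$ converge in law. By Lemma~\ref{l:int} with $\be=b$ they are bounded by $C(|X_1|^{-\al}+|X_2|^{-\al})$, hence uniformly integrable. After division by $F(G'_{vv})$, the limit is the left side of \eqref{e:PF}.
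\end{proof}

\subsection{Statement and proof of the vector inequality}
Assume that, along a subsequence, $d(\mu_N(z),\mu_E)\le\de_N$ with probability tending to one, where $\de_N\to0$. Let $G^{(n)}$ be the resolvent of the upper left $n\times n$ block of $H$, where $N-(\log N)^2\le n\le N$. Let $\mathcal G_n$ be the event that the empirical law of its diagonal is within
$$\de_N+C_0(N-n)(N\eta)^{-1/2}$$
of $\mu_E$. This event is invariant under permutations of the $n$ indices, and $\mathcal G_n\subset\mathcal G_{n-1}$. Any sequence of blocks chosen from these events is admissible, so Lemma~\ref{l:step} holds uniformly on them. We obtain a fractional moment bound in the sense of \cite{AM}.

\begin{prop}\label{p:VI}
Let $\Psi_y=\sum_x|G^{(N-1)}_{xy}(z)|^s$. Then $\EE(\Psi_y;\mathcal G_{N-1})\le C$.
\end{prop}
\begin{proof}
Fix $\theta\in(\lm_s,1)$ and put
$$\Phi_n=\EE\Big(\sum_x|G^{(n)}_{x1}|^sF(G^{(n)}_{xx});\mathcal G_n\Big).$$
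The term $x=1$ is bounded by Lemma~\ref{l:step}. Each other term equals the one with $x=n$. There we use $|G^{(n)}_{n1}|^s\le\sum_v|h_{nv}G^{(n)}_{nn}|^s|G^{(n-1)}_{v1}|^s$, enlarge $\mathcal G_n$ to $\mathcal G_{n-1}$ and apply Lemma~\ref{l:step}. This gives
$$\Phi_n\le C+\theta\,\Phi_{n-1}.$$
As $|G_{x1}|^2\le|G_{xx}|/\eta$, we always have $\Phi_n\le CN/\eta$. Iterating about $(\log N)^2$ times yields $\Phi_{N-2}\le C$. One more step, with the last estimate of Lemma~\ref{l:step}, finishes the proof.
\end{proof}

\subsection{Inserting an eigenvalue}
Let $T_N\to\infty$ with $T_N\le\log N$, and put $\omega_j=\sum_yu_j(y)^2\one\{u_j(y)^2\ge1/T_N\}$. Write $\Xi=\Xi_{N,E}$ and $\Xi(\psi)=\sum_j\psi(x_j)$.

\begin{prop}\label{p:insert}
Let $\psi\ge0$ be Lipschitz with support in $[-L,L]$, and let $\chi:[0,\infty)\to[0,1]$ be Lipschitz. Assume in addition that, with probability tending to one, $\Xi$ has at most $(\log N)^7$ points in $[-N\eta,N\eta]$ and at most $T_N^{1/4}$ points in $[-L-1,L+1]$. Then
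$$\EE\Big(\chi(\Xi(\psi))\sum_j\omega_j\psi(x_j)\Big)\ge\rho(E)\int\psi(x)\,\EE\chi\big(\Xi(\psi)+\psi(x)\big)\,dx-o(1).$$
\end{prop}
\begin{proof}
Take $o=N$. We condition on a minor $H'\in\mathcal G_{N-1}$ that satisfies $\sum_y\Psi_y\le KN$ and, up to one point, the two counting bounds. By Proposition~\ref{p:VI} and interlacing, such minors have probability at least $1-C/K-o(1)$. The estimates below are uniform over them, and we let $K\to\infty$ at the end. Let $\Xi'$ be the point process of $H'$, and let $P$ be its spectral projection for $[E-\eta,E+\eta]$.

\emph{Step 1: the new row couples weakly to $P$.} We have $\Im G'_{yy}\le\eta\Psi_y^{2/s}$. Each normalized eigenvector $u$ in the range of $P$ satisfies $uu^\top\le2\eta\Im G'$. Let $S=\{y\mid\Psi_y\le N^{s/4}\}$. Testing with the signs of $u$ on $S$ gives
$$\Big(\sum_{y\in S}|u(y)|\Big)^2\le2\eta\sum_{x,y\in S}|\Im G'_{xy}|\le2\eta\,(\eta N^{1/2})^{1-s}KN .$$
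Outside $S$ we have $|u(y)|^\al\le2\eta^\al N^{-(s-\al)/4}\Psi_y$. By H\"older's inequality on $S$ and the bound on the rank of $P$, there is $c>0$ with $\sum_yP_{yy}^{\al/2}\le N^{1-\al-c}$. So Lemma~\ref{l:dens}(b) applies to
$$q=N^{2+c}P+T_N^{-1/2}G'^*G'.$$
The event $\mathcal E=\{\as{h,qh}\le1\}$ has probability tending to one.

\emph{Step 2: the resonance condition.} For $|t-E|\le(L+1)/N$ let
$$Q(t)=(H'-t)^{-1}(1-P),\qquad\tilde X(t)=t-h_{oo}+\as{h,Q(t)h}.$$
The spectral theorem gives $|Q(t)-G'|\le C\Im G'$ as operators. On $\mathcal E$ it also gives $1\le\tilde X'(t)\le9T_N^{1/2}$. By Lemma~\ref{l:row}, $-1/G_{oo}(z)$ converges in law to the real variable $X$, and hence so does $\tilde X(t)$. By Lemma~\ref{l:dens}(a) the densities converge uniformly. With Lemmas~\ref{l:dens}(b) and~\ref{l:tree} we get, uniformly in $t$,
\begin{equation}\label{e:res}
\liminf_{\eps\to0}\frac1{2\eps}\PP\big(\mathcal E,\ |\tilde X(t)|<\eps\big)\ge\rho(E)-o(1).
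\end{equation}

\emph{Step 3: the effect on the spectrum.} Let $\tilde H$ be $H$ with $h$ replaced by $(1-P)h$. On $\mathcal E$ we have $\|H-\tilde H\|\le N^{-1-c/2}$. In the window of Step~2, the eigenvalues of $\tilde H$ are those of $H'$, together with the zero $\tilde t=E+\tilde x/N$ of $\tilde X$ if there is one. Such a zero requires $|\tilde X(E)|=O(T_N^{1/2}/N)$, which has probability $o(1)$. So $\Xi(\psi)-\Xi'(\psi)\to0$ in probability.

Suppose that $\mathcal E$ holds and that there is a zero with $|\tilde x|\le L$. Then $\Xi(\psi)=\Xi'(\psi)+\psi(\tilde x)+o(1)$. The normalized eigenvector $\tilde u$ of $\tilde H$ satisfies
$$\tilde u(o)^2=1/\tilde X'(\tilde t),\qquad(H-\tilde t)\tilde u=\tilde u(o)Ph .$$
Hence the component of $\tilde u$ in the spectral subspace $|H-\tilde t|>N^{-1-c/4}$ has norm at most $N^{-c/4}|\tilde u(o)|$. It follows that
$$\sum_{j:|E_j-\tilde t|\le N^{-1-c/4}}u_j(o)^2\ge(1-o(1))/\tilde X'(\tilde t).$$
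The terms with $u_j(o)^2<1/T_N$ contribute $O(T_N^{-3/4})$ and may be dropped.

\emph{Step 4.} By exchangeability, the left side of the proposition is unchanged if $\omega_j$ is replaced by $Nu_j(o)^2\one\{u_j(o)^2\ge1/T_N\}$. By Step~3, its conditional mean given $H'$ is then at least
$$(1-o(1))\,N\,\EE\big(\varphi(\tilde x)/\tilde X'(\tilde t);\mathcal E\big),\qquad\varphi(x)=\big(\psi(x)\chi(\Xi'(\psi)+\psi(x))-o(1)\big)_+ .$$
The quotient is read as zero if there is no zero. It is the limit as $\eps\to0$ of $(2\eps)^{-1}\int\varphi(N(t-E))\one\{|\tilde X(t)|<\eps\}dt$, which is at most $\sup\varphi$. Dominated convergence, Fatou's lemma and \eqref{e:res} give the lower bound $\rho(E)\int\varphi-o(1)$.
\end{proof}

\section{Invariance under finite rank perturbations}\label{s:inv}

In this section $I\subset\Sigma$ is compact. On $I$ the function $m$ is continuous and $\Im m>0$.

\subsection{Uniform integrability}

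\begin{lemma}\label{l:UI}
Let $\eta_N$ be as in Theorem~\ref{t:local}, and let $k=k_N\to\infty$ with $k\le N$. Then
$$F_N(E+i\eta_N):=\frac1k\sum_{x\le k}G_{xx}(E+i\eta_N)\to m(E)\quad\text{in measure on }I.$$
Moreover, the first statement of Theorem~\ref{t:vec} holds.
\end{lemma}
\begin{proof}
Let $\varrho_N(E)=\pi^{-1}\Im F_N(E+i\eta_N)$. By exchangeability, averages of a bounded function of $G_{xx}$ over $k$ and over $N$ indices differ by $O(k^{-1/2})$ in $L^2$. Theorem~\ref{t:local} and $\pi\rho=\EE\Im R$ thus give $\int_I(\rho-\varrho_N)_+\to0$ in probability. Pass to a subsequence along which this holds almost surely and $F_N\to m$ on $\h$.

The Borel transform of $\varrho_N$ is $F_N(\cdot+i\eta_N)$. The part $\min(\varrho_N,\rho)\one_I$ of $\varrho_N$ converges to $\rho\one_I$ in $L^1$. So the boundary values of its transform converge in measure, by the weak type $(1,1)$ inequality. The rest of $\varrho_N$ is non-negative. Its transforms converge on $\h$ to a function whose boundary values are real almost everywhere on $I$. After composition with the Cayley map $\mathsf c$, the boundary values are bounded by one and converge weakly in $L^2(I)$ to a function of modulus one. Hence they converge in norm. This proves the first claim.

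For the second, we may assume $T_N\le\log N$. Put $L_N=T_N^{1/2}$, $\eta_N=L_N/N$ and $b_j=\sum_yu_j(y)^2\one\{Nu_j(y)^2>T_N\}$. Since $\sum_{|x_j|\le L_N}u_j(y)^2\le2\eta_N\Im G_{yy}$, we have
$$\frac1{L_N}\sum_{|x_j|\le L_N}b_j\le\frac2N\sum_y\Im G_{yy}\,\one\{\Im G_{yy}>L_N/2\}.$$
The right side tends to zero in measure, because both the empirical law and the empirical mean of $\Im G_{yy}$ converge. Cut $\R$ into intervals $J$ of length $\eta_N/2$. If the left side is at most $\eps$ at one point of $J$, then $\int_J\sum_{|x_j|\le L}b_j\,dE\le4L\eps|J|$. For each $\eps>0$, such intervals cover $I$ up to a set whose measure tends to zero in probability.
\end{proof}

\subsection{The invariance property}
Microscopic limits of Green functions are studied in \cite{AW}. We call $(\Xi,f)$ a \emph{limit pair} if $\Xi=\sum\de_{x_j}$ is a point process and $f$ is a random Herglotz function with
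$$f(w)-f(w')=\sum_j\Big(\frac1{x_j-w}-\frac1{x_j-w'}\Big),\qquad f(iy)\to i\ \text{ in probability as }y\to\infty .$$
With independent standard Gaussian vectors $v_j\in\R^n$ put
\begin{equation}\label{e:K}
K(w)=f(w)+\sum_j\frac{v_jv_j^\top-1}{x_j-w}.
\end{equation}
The series converges almost surely, and $\Im K>0$ on $\h$. For real symmetric $\Theta$, let $\Xi^\Theta$ be the process whose points in $(-r,r)$ are the zeros, with multiplicity, of
$$\det(K(w)-\Theta)\prod_{|x_j|<r}(x_j-w).$$
The pair is \emph{invariant} if $\Xi^\Theta$ has the law of $\Xi$ for all $n$ and all diagonal $\Theta$. For $n=1$ this operation is a step of the bead process of \cite{NV}.

\begin{prop}\label{p:inv}
Let $E$ be independent of $H$ and uniform on sets $I_N\subset I$ with $\inf|I_N|>0$. Then the processes $\sum_j\de_{\pi\rho(E)x_j}$ are tight, and every limit point belongs to an invariant limit pair.
\end{prop}
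\begin{proof}
\emph{Step 1: the limit.} Put $f_N(w)=N^{-1}\Tr G(E+w/N)=\sum_j(x_j-w)^{-1}$. Averaging over $E$ gives $\EE\sum_j\varphi(x_j)\le C\int\varphi$ for $\varphi\ge0$. Lemma~\ref{l:UI} holds for all sequences $\eta_N$ as in Theorem~\ref{t:local}. So $f_N(iL)-m(E)\to0$ in probability as first $N\to\infty$ and then $L\to\infty$. Thus $(E,\Xi_{N,E},f_N)$ is tight. Let $(E,\Xi,f)$ be a limit point. It satisfies the difference formula above, and $f(iy)\to m(E)$.

With $\be=\Im m(E)$, the points $\be x_j$ and the function $(f(w/\be)-\Re m(E))/\be$ form a limit pair. The random factor $\be$ is harmless here, since $f(iy)$ is equicontinuous in $\log y$ by the Schwarz--Pick lemma. We keep the unscaled pair and define $K$ by \eqref{e:K}. For $\Theta=\operatorname{diag}(\theta_1,\dots,\theta_n)$ we must show that $(E,\Xi^{\Re m+\be\Theta})$ has the law of $(E,\Xi)$.

\emph{Step 2: conditioning on new rows.} Extend $H$ to a matrix $\hat H$ with entries of the same law, by adding $3n$ indices $a,a',a''$ for $a=1,\dots,n$. Fix $k\ge2$, $\de=k^{-2}$ and numbers $r_a,r_a'>0$. Let $\mathcal A$ be the following event:
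\begin{itemize}
\item $h_{aa'}\in[r_a,r_a+\de]$ and $h_{a'a''}\in[r_a',r_a'+\de]$ for all $a$;
\item for each $a$, exactly $k$ old indices $y$ have $|h_{ay}|\in[k^{-1/2},k^{-1/2}+\de]$;
\item the moduli of all other new entries sum to at most $\de$.
\end{itemize}
Let $\mathcal A_0$ be the event that the moduli of all new entries sum to at most $\de$. As $\al<1$, both $N^{2n}\PP(\mathcal A)$ and $\PP(\mathcal A_0)$ have positive limits. We claim that conditioning on either event changes the law of the spectrum of $\hat H$ by $o(1)$ in total variation.

Let $Z$ count the injections of the $3n$ labels into all $N+3n$ indices for which $\mathcal A$ holds. By symmetry, conditioning has the same effect on the spectrum as weighting by $Z/\EE Z$. Here $\EE Z\asymp N^n$. Consider two injections with disjoint images. If no entry between the images exceeds $\de$, we omit these entries and obtain two independent events of probability $(1+o(1))\PP(\mathcal A)$. The other case has probability $O(N^{-4n-1})$. If the images overlap, the prescribed edges form a graph with at most $2n-1$ components, and each edge costs a factor $O(1/N)$. Such pairs contribute $O(N^{2n-1})$. Hence $\EE Z^2\le(1+o(1))(\EE Z)^2$, which proves the claim. The argument for $\mathcal A_0$ is the same, with no prescribed edges.

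Let $r_a'$ take one of two fixed values, one below $\min_I|E|$ and one above $\max_I|E|$. Depending on $E$, we can then choose $r_a'$ and a bounded positive multiple $r_a$ of $\de$ such that
\begin{equation}\label{e:tune}
E+\frac{r_a^2E}{r_a'^2-E^2}=-\Re m(E)-\be\theta_a+O(\de).
\end{equation}
For each $k$ only finitely many events arise. So the claim holds uniformly in $E$ if $k=k_N\to\infty$ slowly enough. We also require $k\le\log N$.

\emph{Step 3: the new rows are asymptotically Gaussian.} Given $\mathcal A$, let $W$ be the $N\times3n$ block of $\hat H$. It is independent of $(E,H)$, and its law is invariant under signed permutations of the rows. Up to $o(1)$ in Hilbert--Schmidt norm, column $a$ has $k$ entries $\pm k^{-1/2}$ at random places, and the columns $a',a''$ vanish. With probability tending to one, the $nk$ places are distinct and can be coupled to independent uniform samples. Put
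$$K_N(w)=W^\top G(E+w/N)W=\sum_j\frac{v_jv_j^\top}{x_j-w},\qquad v_j=\sqrt N\,W^\top u_j .$$
Then $\EE(|v_j|^2\mid E,H)\le C$. For uniform $y$ and a common random sign, the variables $\pm\sqrt Nu_j(y)$ are centered and orthonormal. The first statement of Theorem~\ref{t:vec}, with $T_N=\eps k$, is Lindeberg's condition for them. Thus the $v_j$ with $|x_j|\le L$ converge, conditionally on $(E,H)$, to independent standard Gaussian vectors in $\R^n\oplus0$. Let $1_n$ be the projection onto this subspace.

Next, $K_N(iL)-f_N(iL)1_n\to0$ in probability as $N\to\infty$ and then $L\to\infty$. Indeed, the off-diagonal part of $G$ contributes a conditional second moment of at most $CN^{-2}\Tr G^*G=C\Im f_N(iL)/L$. For the diagonal part we use Lemma~\ref{l:UI}. The errors in $W$ produce Borel transforms of signed measures of total variation $o(1)$, and these vanish in probability by the weak type inequality.

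Now write
$$K_N(w)-f_N(w)1_n=K_N(iL)-f_N(iL)1_n+\sum_j(v_jv_j^\top-1_n)\Big(\frac1{x_j-w}-\frac1{x_j-iL}\Big).$$
For bounded $w$, the terms with $|x_j|>L'$ have total mean size $O_L(1/L')$. Let $N$, $L'$ and $L$ tend to infinity in this order. We find that $K_N\to K\oplus0$ in law, jointly with the points and the vectors $v_j$. The convergence is locally uniform in $|w|<r$ once the terms with $|x_j|<r$ are removed.

\emph{Step 4.} Let $H_{\rm new}$ be the block of the new indices and $z=E+w/N$. Then
$$\det(\hat H-z)=\det(H-z)\det(H_{\rm new}-z-K_N(w)).$$
Eliminate $a'$ and $a''$ and use \eqref{e:tune}. In the limit, the last determinant becomes a non-zero multiple of $\det(K(w)-\Re m-\be\Theta)$. By Hurwitz's theorem, the local spectrum of $\hat H$ given $\mathcal A$ converges to $\Xi^{\Re m+\be\Theta}$. Given $\mathcal A_0$, the same estimates show that $K_N$ and the $v_j$ tend to zero. Since $E\ne0$, the local spectrum then converges to $\Xi$. By Step~2 the two limits have the same law, jointly with $E$.
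\end{proof}

\subsection{A characterization of the sine process}
We use the description of a spectrum by a scattering matrix, as in \cite{DS}, and the following facts on the circular orthogonal ensemble \cite{Fo}. Its law on symmetric unitary $n\times n$ matrices $U$ is invariant under $U\mapsto QUQ^\top$ for unitary $Q$. The matrix $i(1-U)(1+U)^{-1}$ is real symmetric and orthogonally invariant in law. Its eigenvalues $c_j$ have intensity $n\,dc/\pi(1+c^2)$, and the points $nc_j$ converge to $\mathrm{Sine}_1(1/\pi)$.

\begin{prop}\label{p:sine}
If $(\Xi,f)$ is an invariant limit pair, then $\Xi$ is $\mathrm{Sine}_1(1/\pi)$.
\end{prop}
\begin{proof}
Given $f$, the law of $K$ is orthogonally invariant. So $\Xi^\Theta$ has the law of $\Xi$ for every independent real symmetric $\Theta$. We take $\Theta=i(1-U)(1+U)^{-1}$ and let $n\to\infty$. Bounds of the form $O(\cdot)$ hold in probability. Put $S=2i(K+i)^{-1}-1$ and $L=n^{1/4}$.

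\emph{Step 1: $S$ varies slowly.} Let $y=n/30$. With probability tending to one, $|f(iy)|\le3/2$. Then at most $n/10$ points satisfy $|x_j|\le y$, and the others satisfy $\sum x_j^{-2}\le3/y$. Write
$$K(w)=V(D-w)^{-1}V^\top+K_0(w),$$
where $D$ is diagonal with the entries $x_j\in[-y,y]$ and $V$ has the columns $v_j$. Comparison with $f(iy)$ shows that $f(w)-\sum_{|x_j|\le y}(x_j-w)^{-1}$ is bounded by $8$ at $w=0$. Gaussian second moments then give
$$\|K_0(0)\|_\HS^2=O(n),\qquad\|K_0'(0)\|_\HS^2=O(1/n).$$
On $[-L,L]$ we have $0\le K_0'(w)\le4K_0'(0)$, so $\|K_0(w)-K_0(0)\|=O(n^{-1/4})$.

Let $B=(K_0+i)^{-1}$ and $A=D-w+V^\top BV$. Then $-\Im A=V^\top(K_0^2+1)^{-1}V$. At least $n/2$ eigenvalues of $K_0(0)$ are $O(1)$. The Gaussian matrix $V$ is independent of $K_0$ and has at most $n/10$ columns. By the standard bounds on its extreme singular values, $\|V\|=O(\sqrt n)$ and $\|A^{-1}\|\le\|(\Im A)^{-1}\|=O(1/n)$, uniformly on $[-L,L]$. We have
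$$(K+i)^{-1}=B-BVA^{-1}V^\top B,\qquad(K+i)^{-1}V(D-w)^{-1}=BVA^{-1}.$$
So $S$ is analytic near $[-L,L]$, and $S'=-2i(K+i)^{-1}K'(K+i)^{-1}$ satisfies
$$\sup_{[-L,L]}\|S'\|_\HS=O(n^{-1/2}).$$
Moreover, $\det(D-w)\det(K+i)=\det(K_0+i)\det A$ has no zeros there. Hence the points of $\Xi^\Theta$ in $[-L,L]$ are the zeros of $\det(S(w)-U)$.

\emph{Step 2: reduction to a linear problem.} The matrix $S(0)$ is symmetric and unitary, so $QS(0)Q^\top=1$ for some unitary $Q$. Apply the map $U\mapsto i(1-U)(1+U)^{-1}$ to $QS(w)Q^\top$ and to $QUQ^\top$, and call the results $\Lambda(w)$ and $\mathsf C$. Then $\mathsf C$ has the law of $\Theta$ and is independent of $\Lambda$. The function $\Lambda$ has positive definite imaginary part on $\h$, is real and analytic on $[-L,L]$, and vanishes at $0$. With $Y=\Lambda'(0)>0$, its Herglotz representation gives
$$(1+|w|/L)^{-1}Y\le\Lambda(w)/w\le(1-|w|/L)^{-1}Y\qquad(0<|w|<L).$$
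As $\Lambda'>0$, the zeros of $\det(\Lambda(w)-\mathsf C)$ are counted by the change in the number of positive eigenvalues. So on bounded sets they agree, up to factors $1+o(1)$, with the zeros of $\det(wY-\mathsf C)$. These are the reciprocals of the eigenvalues of $Y^{1/2}\mathsf C^{-1}Y^{1/2}$. By Step~1, $\|Y\|_\HS=O(n^{-1/2})$ and $t_n:=\Tr Y=O(1)$.

\emph{Step 3.} The eigenvectors $o_j$ of $\mathsf C$ form a Haar distributed basis, independent of the $c_j$. Given $Y$, the variables $n\as{o_j,Yo_l}-t_n\de_{jl}$ have second moments at most $2\|Y\|_\HS^2$. Split
$$Y^{1/2}\mathsf C^{-1}Y^{1/2}=\sum_jc_j^{-1}\,Y^{1/2}o_jo_j^\top Y^{1/2}$$
according to whether $|nc_j|\le r$ or not. The non-zero eigenvalues of the first part are $t_n/(nc_j)+o(1)$. The squared Hilbert--Schmidt norm of the second part has conditional mean at most
$$(t_n^2+2\|Y\|_\HS^2)\sum_{|nc_j|>r}\frac1{(nc_j)^2}+2\|Y\|_\HS^2\Big(\sum_{|nc_j|>r}\frac1{|nc_j|}\Big)^2=O\Big(\frac1r+\frac{(\log n)^2}n\Big).$$
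Let $t_n\to t$ in law along a subsequence, and then let $r\to\infty$. By Weyl's inequality, $\Xi$ is distributed as $\mathrm{Sine}_1(t/\pi)$ with an independent random $t\ge0$, where $t=0$ means the empty process. By ergodicity of the sine process, $\Im f(iy)=\sum_jy/(x_j^2+y^2)$ tends to $t$ in law. Hence $t=1$.
\end{proof}

\section{Proof of the theorems}\label{s:proofs}

\begin{proof}[Proof of Theorems~\ref{t:stat} and~\ref{t:vec} on $\Sigma$]
The statement on eigenvectors is part of Lemma~\ref{l:UI}. Let $I\subset\Sigma$ be compact and let $F$ be a bounded continuous function of configurations. For $\eps>0$, let $I_N$ be the set of $E\in I$ with
$$\EE F\Big(\sum_j\de_{\pi\rho(E)x_j}\Big)>\EE F(\mathrm{Sine}_1(1/\pi))+\eps .$$
If $|I_N|$ stayed bounded below along a subsequence, this would contradict Propositions~\ref{p:inv} and~\ref{p:sine}. So $|I_N|\to0$, and the same holds for $-F$. Using a countable convergence determining family of functions $F$, every subsequence has a further subsequence along which the rescaled processes converge in law for almost every $E\in I$. Undoing the scaling by $\pi\rho(E)$ gives the claim.
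\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:stat} and~\ref{t:vec} outside $\Sigma$]
By Proposition~\ref{p:lm} it suffices to treat compact sets $I$ of regular energies $E\notin\Sigma$ with $\lm(E)<1$. We may assume $T_N\le\log N$. Note that $\int\Xi_{N,E}([-r,r])\,dE=2r$. By this identity and Theorem~\ref{t:local}, every subsequence has a further subsequence along which the hypotheses of Proposition~\ref{p:insert} hold for almost every $E\in I$ and all $L$.

The choice $\chi=1$ gives $\liminf\EE\sum_j\omega_j\psi(x_j)\ge\rho(E)\int\psi$ almost everywhere on $I$. On the other hand, weak convergence of the eigenvalue distribution and compactness of $I$ give
$$\limsup_N\int_I\EE\,\Xi_{N,E}(\psi)\,dE\le\int_I\rho(E)\,dE\int\psi .$$
Since $\omega_j\le1$, both $\EE\sum_j\omega_j\psi(x_j)$ and $\EE\,\Xi_{N,E}(\psi)$ converge to $\rho(E)\int\psi$ in $L^1(I)$. Their difference tends to zero, which is the second statement of Theorem~\ref{t:vec}.

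Pass to a subsequence with convergence almost everywhere, for a countable dense family of functions $\psi$. The sum of the inequalities of Proposition~\ref{p:insert} for $\chi$ and for $1-\chi$ is then an asymptotic equality. So each of them is one, and the weights $\omega_j$ may be omitted. Take $\chi(u)=e^{-tu}$ and put $\mathcal L_N(t)=\EE e^{-t\Xi_{N,E}(\psi)}$. We obtain
$$\mathcal L_N'(t)=-\mathcal L_N(t)\,\rho(E)\int\psi e^{-t\psi}+o(1),$$
with an error that is bounded on $[0,1]$. Integration gives $\mathcal L_N(1)\to\exp(-\rho(E)\int(1-e^{-\psi}))$. This is the Laplace functional of $\mathrm{Poi}(\rho(E))$.
\end{proof}

\end{document}
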